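\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\numberwithin{equation}{section}

\title[Conservative noise prevents blow-up]{Absence of blow-up and enhanced dispersion for the focusing Schr\"odinger equation with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing nonlinear Schr\"odinger equation on $\R^d$ with a real random potential, white in time and homogeneous in space. In every dimension and for every energy-subcritical power, we show that a strong potential with short correlation length makes large solutions global with probability close to one, although it conserves their mass. In particular the probability of blow-up vanishes in the white noise limit in dimension one, and for weak noise in the cubic two-dimensional equation, as numerical simulations had predicted.
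\end{abstract}

\maketitle

\section{Introduction}

Let $d\geq1$ and $\sigma\geq 2/d$, with $\sigma<2/(d-2)$ if $d\geq3$. The subject of this paper is blow-up for the stochastic Schr\"odinger equation
\begin{align}\label{eq:nls}
i\,d\psi+\left(\Delta\psi+|\psi|^{2\sigma}\psi\right)dt=\psi\circ dW
\quad\mbox{ in }[0,\infty)\times\R^d,
\end{align}
with deterministic initial value $\psi_0\in H^1(\R^d)$. The product is a Stratonovich one, and $W$ is a real centered Gaussian field with
\begin{align*}
\E[W_t(x)W_s(y)]=(t\wedge s)\,\mu\,Q(N(x-y)),\qquad
Q(x)\coloneqq\int\vartheta(x+z)\vartheta(z)\,dz,
\end{align*}
where $\vartheta$ is a fixed real Schwartz function with $\|\vartheta\|_{L^2}=1$. Thus $\mu$ is the \emph{intensity} of the noise and $1/N$ its \emph{correlation length}. Since $W$ is real, the mass $\|\psi_t\|_{L^2}^2$ is constant along every path, and the noise is called \emph{conservative}. When $\mu=\epsilon^2N^d$, the potential $\partial_tW$ is a space-time white noise of amplitude $\epsilon$, convolved in space with $N^d\vartheta(N\cdot)$.

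Without noise, \eqref{eq:nls} has solutions that blow up in finite time \cite{Gl77}, while for $\sigma<2/d$ all solutions are global. Simulations by Debussche and Di Menza \cite{DeDM02} in dimension one, and by Barton-Smith, Debussche and Di Menza \cite{BSDeDM05} for the cubic equation in dimension two, suggested that a conservative noise stops the collapse when it is white in space; see \cite{MiRoYa21} for later simulations.

The rigorous results point in the opposite direction. For $\sigma>2/d$ and a spatially regular, decaying, non-degenerate noise, de Bouard and Debussche \cite{dBDe05} proved that every sufficiently regular and localized nonzero datum blows up with positive probability. Blow-up solutions for $\sigma=2/d$ are constructed in \cite{FaSuZh22}. As far as we know, it has remained open whether a homogeneous or decaying conservative noise can make blow-up unlikely, even on a bounded time interval. We show that it can, on the whole half-line.

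The statements involve the exponents
\begin{align}\label{eq:exponents}
r\coloneqq2\sigma+2,\quad
\beta\coloneqq d\Big(\frac12-\frac1r\Big),\quad
\alpha\coloneqq\frac{1-\beta}{2\sigma\beta},\quad
\gamma\coloneqq\frac32\min\Big\{\beta,\frac d4\Big\}.
\end{align}
The assumptions on $\sigma$ give $0<\beta<1$ and $0<\alpha\leq1/2$, with $\alpha=1/2$ exactly when $\sigma=2/d$. We write $T^*$ for the maximal existence time in $H^1$; see Section~\ref{ssec:solution}.

\begin{theorem}[Absence of blow-up]\label{thm:main}
For every $n\geq1$ there is $K=K(d,\sigma,\vartheta,n)$ with the following property. If $\mu\geq1$, $N\geq K\mu^{1-\alpha}$ and $\|\psi_0\|_{H^1}\leq R$, then
\begin{align*}
\PP\{T^*<\infty\}\leq C\mu^{-n},
\end{align*}
where $C$ depends only on $d,\sigma,\vartheta,n$ and $R$.
\end{theorem}

The noise is never switched off, and it is not adjusted to the shape or the position of the datum. In view of \cite{dBDe05}, one should not expect the probability to be zero for a fixed noise. Our second result says that the global solutions also decay.

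\begin{theorem}[Enhanced dispersion]\label{thm:decay}
The constants in Theorem~\ref{thm:main} can be chosen so that there is an event $\Omega_0\subset\{T^*=\infty\}$ with $\PP(\Omega_0)\geq1-C\mu^{-n}$ and
\begin{align*}
\E\left[\one_{\Omega_0}\|\psi_t\|_{L^r}^n\right]^{1/n}
\leq C\mu^{\alpha\beta}(1+\mu t)^{-\gamma},\qquad t\geq0.
\end{align*}
\end{theorem}

Free waves decay in $L^r$ like $t^{-\beta}$. For $\sigma\leq1$ the theorem gives the faster rate $t^{-3\beta/2}$. This is the rate of a mass spread over distances of order $t^{3/2}$, the known growth law for the root mean square displacement in a white-in-time potential \cite{JaKu82}.

The prediction of \cite{DeDM02,BSDeDM05} follows, in this form.

\begin{corollary}[White noise limit]\label{cor:white}
Let $\psi_0\in H^1$, and let $\psi^N$ be the solution with $\mu=\epsilon^2N^d$, with existence time $T_N^*$. Assume either that $d=1$, with $\sigma\geq2$ and $\epsilon>0$ arbitrary, or that $d=2$, $\sigma=1$ and $0<\epsilon\leq\epsilon_0$, where $\epsilon_0>0$ depends only on $\vartheta$. Then
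\begin{align*}
\PP\{T^*_N<\infty\}=O(N^{-2})\quad\mbox{ as }N\to\infty,
\end{align*}
and almost surely $T_N^*=\infty$ for all large integers $N$. Moreover $\|\psi^N_t\|_{L^r}\to0$ in probability for every $t>0$.
\end{corollary}

The last assertion shows that the mollified solutions have no nontrivial limit, so the question has to be asked for the approximations. We do not reach the white noise scaling for large $\epsilon$ or $\sigma>1$ in dimension two, nor in dimension $d\geq3$. In those cases Theorem~\ref{thm:main} covers noises whose intensity grows more slowly with $N$.

Our starting point is the mechanism behind the quantitative mixing theorem of Pappalettera \cite{Pa22}, which goes back to \cite{Ga20,FlGaLu22}. A random field may have large pointwise variance while its covariance operator has small norm on $L^2$. The first quantity produces a deterministic dissipative operator. The second bounds the remaining martingale in a negative Sobolev norm, and a mild formulation transfers this bound to the solution. For \eqref{eq:nls} the two quantities are $\mu$ and a multiple of $\mu N^{-d}$.

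The dissipative operator acting on $\psi$ is the damping $-\mu/2$, and strong damping is known to prevent blow-up \cite{OhTo09}. This alone does not suffice. The mass lost by the damped wave is still present as a rapidly oscillating random field, which is large in $H^1$ and on which the nonlinearity keeps acting. We therefore apply the mechanism a second time, to the density $|e^{i(t-s)\Delta}\psi_s|^2$ of the linear evolution. As a function of $s$, this density solves an equation with an eddy diffusivity of order $\mu N^2(t-s)^2$, and we estimate it in a negative Sobolev norm. Galilean invariance then turns this weak bound on the density into a bound on the wave in $L^r$.

Earlier results on the prevention of blow-up by noise for Schr\"odinger equations concern other perturbations. In \cite{BaRoZh17,HeRoZh19,SpZhZh25} the random potential has a large imaginary part, so that mass is not pathwise conserved, and a rescaling puts a decaying factor in front of the nonlinearity. In \cite{BrFeMaZa} the noise is superlinear in $\psi$, and in \cite{DeTs11} it multiplies the Laplacian.

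For the Navier--Stokes equations, transport noise suppresses blow-up with high probability \cite{FlLu21,Ag26}. There, viscosity eventually makes the solution small, an effect with no counterpart here.

On the linear side, Fan and Xu \cite{FaXu21} prove dispersive decay for a small, spatially decaying noise in dimension $d\geq3$. Equations for the moments of the linear model are classical in the theory of waves in random media \cite{DaPa84,GaSo16}, and identity \eqref{eq:density} below belongs to that theory. What we need, and prove in Proposition~\ref{prop:linear}, is a decay estimate for high moments that is valid at all times and for data in $L^2$.

\subsection{Structure of the paper}
Section~\ref{sec:def} lists the standard inequalities we use, describes the noise and constructs the maximal solution. Section~\ref{sec:est} contains estimates on time intervals of length $1/\mu$ and the statement of the key Proposition~\ref{prop:linear}. In Section~\ref{sec:main} we deduce the results above, by treating the effect of the nonlinearity on each such interval as a new datum for the linear equation. Section~\ref{sec:proof} proves Proposition~\ref{prop:linear}.

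\section{Notation and preliminaries}\label{sec:def}

The constants implicit in $\lesssim$ may depend on $d,\sigma,\vartheta$ and on the exponents involved. They do not depend on $\mu$, $N$, time or the data, unless a subscript says so. We write $\|\cdot\|_\ell$ for the norm of $L^\ell(\R^d)$, and
\begin{align*}
\|f\|_{p,\ell}\coloneqq\E\left[\|f\|_\ell^p\right]^{1/p},\qquad
w(t)\coloneqq\frac1{1+\mu t},\qquad
\hat f(\eta)\coloneqq\int e^{-i\eta\cdot x}f(x)\,dx.
\end{align*}
For $\ell\geq2$ let $\beta_\ell\coloneqq d(1/2-1/\ell)$ and $\beta_\ell^*\coloneqq\min\{\beta_\ell,d/4\}$. Thus $\beta=\beta_r$, and $\gamma=3\beta^*/2$ with $\beta^*\coloneqq\beta_r^*$.

\subsection{Functional analytic preliminaries}
Let $U(t)\coloneqq e^{it\Delta}$ and $q\coloneqq2/\beta>2$. For a compact interval $I$ set $X(I)\coloneqq C(I,L^2)\cap L^q(I,L^r)$, and let $X^1(I)$ consist of the functions which belong to $X(I)$ together with their gradient. We use the embedding $H^1\subset L^r$ and the dispersive and Strichartz estimates \cite[Chapter~2]{Ca03}:
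\begin{gather}
\|U(t)f\|_r\lesssim|t|^{-\beta}\|f\|_{r'},\label{eq:disp}\\
\|U(\cdot)f\|_{X(I)}\lesssim\|f\|_2,\qquad
\Big\|\int_{\min I}^{\cdot}U(\cdot-s)G_s\,ds\Big\|_{X(I)}\lesssim\|G\|_{L^{q'}(I,L^{r'})}.\label{eq:str}
\end{gather}
The last norm may be replaced by that of $L^1(I,L^2)$. Galilean invariance reads
\begin{align}\label{eq:gal}
U(\tau)(e^{ik\cdot x}f)(x)=e^{ik\cdot x-i\tau|k|^2}\,(U(\tau)f)(x-2\tau k).
\end{align}
By H\"older's inequality, the nonlinearity $F(f)\coloneqq|f|^{2\sigma}f$ satisfies
\begin{align}\label{eq:F}
\begin{split}
\|F(f)-F(g)\|_{r'}&\lesssim(\|f\|_r+\|g\|_r)^{2\sigma}\|f-g\|_r,\\
\|F(f)\|_{W^{1,r'}}&\lesssim\|f\|_r^{2\sigma}\|f\|_{W^{1,r}}.
\end{split}
\end{align}

Let $\{B^j\}_{j\geq1}$ be independent Brownian motions on a space $(\Omega,\{\F_t\},\PP)$ with the usual conditions. For $2\leq p,\ell<\infty$ and predictable $H^j$, the Burkholder--Davis--Gundy inequality in $L^\ell$ \cite{vNVeWe07}, followed by Minkowski's inequality, gives
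\begin{align}\label{eq:bdg}
\Big\|\sum_j\int_IH^j_s\,dB^j_s\Big\|_{p,\ell}^2
\lesssim\int_I\Big\|\sum_j|H^j_s|^2\Big\|_{p/2,\ell/2}\,ds.
\end{align}
The same inequality in $L^q(I,L^r)$, together with \eqref{eq:str} and Doob's inequality, gives the stochastic Strichartz estimate \cite{BrMi14,Ho18}
\begin{align}\label{eq:sstr}
\E\Big\|\sum_j\int_{\min I}^\cdot U(\cdot-s)H^j_s\,dB^j_s\Big\|_{X(I)}^p
\lesssim\E\Big(\int_I\sum_j\|H^j_s\|_2^2\,ds\Big)^{p/2}.
\end{align}

Finally, if $0\leq a\leq b$ and $b>1$, splitting the range at its midpoint shows that
\begin{align}\label{eq:conv}
\begin{split}
\int_0^t\mu\,w(t-s)^aw(s)^b\,ds&\lesssim w(t)^a,\\
\sum_{k=0}^m(1+m-k)^{-a}(1+k)^{-b}&\lesssim(1+m)^{-a}.
\end{split}
\end{align}

\subsection{The model}
Let $\{b_j\}$ be an orthonormal basis of $L^2(\R^d,\R)$. We realize the noise as
\begin{align*}
W_t=\sum_je_jB^j_t,\qquad e_j\coloneqq\sqrt\mu\,N^{d/2}\,\vartheta(N\cdot)*b_j.
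\end{align*}
Parseval's identity gives $\sum_je_j(x)e_j(y)=\mu Q(N(x-y))$. It also shows that $\sum_j|\partial^ae_j(x)|^2$ is a finite constant for each multi-index $a$. Hence
\begin{align}\label{eq:HS}
\sum_j\|e_jf\|_2^2=\mu\|f\|_2^2,\qquad
\sum_j\|e_jf\|_{H^k}^2\lesssim_{k,\mu,N}\|f\|_{H^k}^2.
\end{align}

The function $Q$ is the Fourier transform of the even probability density $m\coloneqq(2\pi)^{-d}|\hat\vartheta|^2$. So $Q<1$ away from the origin, $Q$ tends to zero at infinity, and its Hessian at the origin is negative definite. It follows that
\begin{align}\label{eq:Q}
1-Q(x)\gtrsim\min\{1,|x|^2\}.
\end{align}
For $\tau>0$ let $g_\tau(x)\coloneqq(2N\tau)^{-d}m(x/(2N\tau))$. This is a probability density, and $\hat g_\tau(\eta)=Q(2N\tau\eta)$.

\begin{lemma}\label{lem:noise}
For $h\in L^1$, respectively $h\in L^2$,
\begin{align}\label{eq:cov}
\sum_j\Big|\int e_jh\Big|^2\leq\mu\|h\|_1^2,\qquad
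\sum_j\Big|\int e_jh\Big|^2\lesssim\mu N^{-d}\|h\|_2^2.
\end{align}
For $f\in L^2$ and $\tau>0$,
\begin{align}\label{eq:spread}
\sum_j|U(\tau)(e_jf)|^2=\mu\,g_\tau*|U(\tau)f|^2.
\end{align}
\end{lemma}

\begin{proof}
The sum in \eqref{eq:cov} equals $\mu N^d\|\vartheta(-N\cdot)*h\|_2^2$, and Young's inequality gives both bounds. For $h\in L^1$ the same sum equals
\begin{align*}
\mu\int m(k)\Big|\int e^{iNk\cdot y}h(y)\,dy\Big|^2dk.
\end{align*}
Let $f$ be a Schwartz function, and take for $h(y)$ the product of $f(y)$ and the kernel of $U(\tau)$ at $x-y$. By \eqref{eq:gal}, the inner integral has modulus $|U(\tau)f|(x-2N\tau k)$. This proves \eqref{eq:spread} for such $f$. Both sides are continuous from $L^2$ to $L^1$, so the general case follows.
\end{proof}

\subsection{Notion of solution to \eqref{eq:nls}}\label{ssec:solution}
The It\^o form of \eqref{eq:nls} is
\begin{align}\label{eq:ito}
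d\psi=\Big(i\Delta\psi-\frac\mu2\psi+iF(\psi)\Big)dt-i\sum_je_j\psi\,dB^j.
\end{align}

\begin{definition}
A maximal solution consists of a stopping time $T^*>0$ and an adapted process $\psi$ with paths in $C([0,T^*),H^1)$, starting from $\psi_0$, such that \eqref{eq:ito} holds in $H^{-1}$ on $[0,T^*)$ and $\sup_{t<T^*}\|\psi_t\|_{H^1}=\infty$ almost surely on $\{T^*<\infty\}$.
\end{definition}

For $\F_s$-measurable $f\in L^p(\Omega,L^2)$, let $S(t,s)f$ be the solution of \eqref{eq:ito} with $F=0$ and value $f$ at time $s$. By \eqref{eq:HS} it exists and is unique, and it lies in $L^p(\Omega,C([s,T],H^k))$ whenever $f\in L^p(\Omega,H^k)$. It is linear in $f$, and $S(t,u)S(u,s)=S(t,s)$. It\^o's formula and \eqref{eq:HS} give
\begin{align}\label{eq:mass}
\|S(t,s)f\|_2=\|f\|_2\quad\mbox{almost surely}.
\end{align}

The next result is proved by the truncation method of \cite{dBDe03}. We include the argument because our noise does not decay in space.

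\begin{proposition}\label{prop:local}
For every $\psi_0\in H^1$ there is a unique maximal solution. Let $p\geq2$ satisfy $\beta+2\sigma/p<1$, and let $\varrho\leq T^*$ be a stopping time with $\int_0^\varrho\|\psi_t\|_r^p\,dt\leq A$ almost surely, for some constant $A$. Then:
\begin{itemize}
\item[(i)] $\varrho<T^*$ almost surely on $\{\varrho<\infty\}$;
\item[(ii)] equation \eqref{eq:ito} with $\one_{t<\varrho}F$ in place of $F$ has a global solution $\phi$, equal to $\psi$ on $[0,\varrho)$, and $\phi\in L^p(\Omega,C([0,T],H^1))$ for every $T$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $F_k(f)\coloneqq\chi(\|f\|_r/k)F(f)$, where $\chi$ is Lipschitz, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By \eqref{eq:F}, the map $F_k:L^r\to L^{r'}$ has Lipschitz constant $\lesssim k^{2\sigma}$, and $\|F_k(f)\|_{W^{1,r'}}\lesssim k^{2\sigma}\|f\|_{W^{1,r}}$.

Replace $F$ in \eqref{eq:ito} by $F_k$, possibly switched off at a given stopping time, and write the equation in mild form with respect to $U$. By \eqref{eq:str}, \eqref{eq:sstr} and \eqref{eq:HS}, the resulting map on adapted processes in $L^p(\Omega,X(I))$ has Lipschitz constant
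\begin{align*}
\lesssim k^{2\sigma}|I|^{1-\beta}+\mu|I|+(\mu|I|)^{1/2}.
\end{align*}
If $|I|$ is small in terms of $k,\mu,N$, the map is a contraction. The same estimates for the gradient show that it then preserves a ball of $L^p(\Omega,X^1(I))$, of radius proportional to the $L^p(\Omega,H^1)$ norm of the datum. The fixed point inherits this bound by lower semicontinuity, and its paths are continuous in $H^1$ by the mild formula. Since $|I|$ does not depend on the datum, the solution is global. After stopping, the Lipschitz estimate also shows that two solutions agree as long as their equations do.

Let $\psi^k$ be the solution with nonlinearity $F_k$, and let $\tau_k\coloneqq k\wedge\inf\{t:\|\psi^k_t\|_r\geq k\}$. The processes $\psi^k$ are consistent up to the increasing times $\tau_k$. They define the unique maximal solution, with $T^*=\lim_k\tau_k$.

Now let $\phi^k$ be the solution with nonlinearity $G^k\coloneqq\one_{t<\varrho\wedge\tau_k}F_k(\phi^k)$. It equals $\psi$ up to time $\varrho\wedge\tau_k$. By \eqref{eq:F} and H\"older's inequality,
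\begin{align*}
\|G^k\|_{L^{q'}(I,W^{1,r'})}\lesssim A^{2\sigma/p}|I|^{1-\beta-2\sigma/p}\|\phi^k\|_{X^1(I)}.
\end{align*}
So the estimate in $L^p(\Omega,X^1(I))$ closes on intervals whose length is independent of $k$, and $\E\sup_{t\leq T}\|\phi^k_t\|_{H^1}^p$ is bounded in $k$.

For $k>T$, on the event $\{\tau_k\leq\varrho\wedge T\}$ we have $\|\phi^k_{\tau_k}\|_r\geq k$. Hence the probability of this decreasing sequence of events tends to zero. Almost surely, then, $\varrho\wedge T<\tau_k$ for large $k$, which proves (i). It also shows that $\phi^k$ is eventually independent of $k$ on $[0,T]$. The limit $\phi$ satisfies (ii) by Fatou's lemma.
\end{proof}

\section{Useful estimates}\label{sec:est}

From now on we keep the damping inside the semigroup. For a starting time $s_0$ and an adapted process $\zeta$, define
\begin{align*}
\Gamma_s(\zeta)\coloneqq-i\sum_j\int_{s_0}^se^{-\mu(s-u)/2}U(s-u)(e_j\zeta_u)\,dB^j_u.
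\end{align*}
A solution of \eqref{eq:ito} with a source $G$ in place of $F(\psi)$ satisfies
\begin{align}\label{eq:mild}
\begin{split}
\zeta_s={}&e^{-\mu(s-s_0)/2}U(s-s_0)\zeta_{s_0}\\
&+i\int_{s_0}^se^{-\mu(s-u)/2}U(s-u)G_u\,du+\Gamma_s(\zeta).
\end{split}
\end{align}
The group $U$ is unbounded on $L^\ell$ for $\ell>2$. For this reason we estimate $U(t-s)\zeta_s$, with the final time $t$ fixed.

\begin{lemma}\label{lem:short}
Let $2\leq p,\ell<\infty$ and $s_0\leq s\leq t$. Let $\zeta\in L^p(\Omega,C([s_0,s],H^k))$ be adapted, where $H^k\subset L^\ell$. Then
\begin{align}\label{eq:Gamma}
\|U(t-s)\Gamma_s(\zeta)\|_{p,\ell}^2
\lesssim\int_{s_0}^s\mu e^{-\mu(s-u)}\big\|g_{t-u}*|U(t-u)\zeta_u|^2\big\|_{p/2,\ell/2}\,du.
\end{align}
If in addition $s-s_0\leq1/\mu$ and $\zeta=h+\Gamma(\zeta)$ on $[s_0,s]$, then
\begin{align}\label{eq:short}
\|U(t-s)\zeta_s\|_{p,\ell}\lesssim\sup_{u\in[s_0,s]}\|U(t-u)h_u\|_{p,\ell}.
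\end{align}
\end{lemma}

\begin{proof}
Inequality \eqref{eq:Gamma} follows from \eqref{eq:bdg} and \eqref{eq:spread}. Convolution with $g_{t-u}$ is a contraction of $L^{\ell/2}$. Hence the bounded function $z(u)\coloneqq\|U(t-u)\zeta_u\|_{p,\ell}^2$ satisfies
\begin{align*}
z(u)\lesssim\|U(t-u)h_u\|_{p,\ell}^2+\mu\int_{s_0}^uz(u')\,du',
\end{align*}
and Gronwall's lemma gives \eqref{eq:short}.
\end{proof}

In particular, for $\F_{s_0}$-measurable $f\in L^p(\Omega,H^k)$,
\begin{align}\label{eq:shortS}
\|S(s,s_0)f\|_{p,\ell}\lesssim\|U(s-s_0)f\|_{p,\ell},\qquad0\leq s-s_0\leq1/\mu.
\end{align}
On longer intervals this argument loses a factor exponential in $\mu(s-s_0)$. The next proposition replaces that loss by decay. It is proved in Section~\ref{sec:proof}.

\begin{proposition}\label{prop:linear}
Let $p\geq4$. There is $c_0=c_0(d,\vartheta,p)\in(0,1]$ such that the following holds when $\mu\leq c_0N^2$. Set $\lambda\coloneqq\mu/N$. For $2\leq\ell<\infty$, $s,t\geq0$ and $\F_s$-measurable $f\in L^p(\Omega,L^2)$,
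\begin{align}\label{eq:linA}
\|S(s+t,s)f\|_{p,\ell}\lesssim e^{-\mu t/2}\|U(t)f\|_{p,\ell}
+\lambda^{\beta_\ell}w(t)^{3\beta^*_\ell/2}\|f\|_{p,2}.
\end{align}
If $\hat f$ is supported in $\{|\eta|\leq L\}$, then also
\begin{align}\label{eq:linB}
\|S(s+t,s)f\|_{p,\ell}\lesssim\big(L^{\beta_\ell}+\lambda^{\beta_\ell-\beta_\ell^*}L^{\beta_\ell^*}\big)\|f\|_{p,2}.
\end{align}
\end{proposition}

\section{Absence of blow-up and enhanced dispersion}\label{sec:main}

We first fix the parameters. Note that $(2\sigma+1)\gamma>1$. Indeed, if $\sigma\leq1$ then $\beta^*=\beta\geq1/(\sigma+1)$, while if $\sigma>1$ then $\gamma=3d/8$. We can therefore choose $\theta\in(0,1/2)$, depending only on $d$ and $\sigma$, such that
\begin{align}\label{eq:nu}
\nu\coloneqq(2\sigma+1)(1-2\theta)\gamma>\max\{1,\gamma\}.
\end{align}
Set $\kappa\coloneqq\alpha\theta\beta^*/4$ and $\kappa'\coloneqq\kappa\min\{1,2\sigma\}$. Given $n$, take $p\geq\max\{4,n\}$ so large that
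\begin{align}\label{eq:p}
\beta+\frac{2\sigma+1}p<1,\qquad\theta\gamma p>1,\qquad\kappa'p\geq n,
\end{align}
and let $K\coloneqq c_0^{-1/2}$, with $c_0$ from Proposition~\ref{prop:linear}.

Assume the hypotheses of Theorem~\ref{thm:main}, and define
\begin{align*}
\Lambda\coloneqq\mu^\alpha,\qquad M\coloneqq\Lambda^\beta\mu^{-\kappa}.
\end{align*}
Since $\alpha\leq1/2$, we have $\mu\leq c_0N^2$, so Proposition~\ref{prop:linear} applies. Moreover
\begin{align}\label{eq:Lambda}
\max\{1,\lambda\}\leq\Lambda\leq\mu^{1/2},\qquad
\mu^{\beta-1}M^{2\sigma}=\mu^{-2\sigma\kappa},
\end{align}
the identity being a consequence of the definition of $\alpha$.

\subsection{Estimate on the linear part}

\begin{lemma}\label{lem:datum}
For every $t\geq0$,
\begin{align*}
\|S(t,0)\psi_0\|_{p,r}\lesssim R\,\min\big\{\Lambda^\beta w(t)^\gamma,\ M\mu^{-\kappa}w(t)^{(1-\theta)\gamma}\big\}.
\end{align*}
\end{lemma}

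\begin{proof}
The first bound follows from \eqref{eq:linA}, since $\|U(t)\psi_0\|_r\lesssim R$.

For the second, write $\psi_0=f_1+f_2$, where $\hat f_1$ is the restriction of $\hat\psi_0$ to $\{|\eta|\leq\Lambda^{1/2}\}$. Then $\|f_2\|_2\lesssim\Lambda^{-1/2}R$ and $\|U(t)f_2\|_r\lesssim R$. Apply \eqref{eq:linB} to $f_1$ and \eqref{eq:linA} to $f_2$. Since $\beta^*\leq\beta<1$,
\begin{align*}
\|S(t,0)\psi_0\|_{p,r}\lesssim R\big(\Lambda^{\beta/2}+\Lambda^{\beta-\beta^*/2}+1+\Lambda^{\beta-1/2}\big)\lesssim R\Lambda^{\beta-\beta^*/2}.
\end{align*}
Multiply this bound to the power $\theta$ by the first bound to the power $1-\theta$, and use $\Lambda^{-\theta\beta^*/2}=\mu^{-2\kappa}$.
\end{proof}

\subsection{Estimate on the nonlinear part}
For $t\leq T^*$ define
\begin{align*}
\mathcal I(t)\coloneqq\mu\int_0^t\left(\frac{\|\psi_s\|_r}{Mw(s)^{(1-2\theta)\gamma}}\right)^pds,\qquad
\varrho\coloneqq T^*\wedge\inf\{t<T^*:\mathcal I(t)\geq1\}.
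\end{align*}
Then $\mathcal I(\varrho)\leq1$. Since $w\leq1$, Proposition~\ref{prop:local} applies with $A=M^p/\mu$. Let $\phi$ be the process it provides.

\begin{proposition}\label{prop:nonlinear}
For every $t\geq0$,
\begin{align*}
\|\phi_t-S(t,0)\psi_0\|_{p,r}\lesssim M\mu^{-2\sigma\kappa}w(t)^\gamma.
\end{align*}
\end{proposition}

\begin{proof}
Let $t_k\coloneqq k/\mu$, $I_k\coloneqq[t_k,t_{k+1}]$, $G_s\coloneqq\one_{s<\varrho}F(\phi_s)$ and $P\coloneqq p/(2\sigma+1)$. We have $\|G_s\|_{r'}=\one_{s<\varrho}\|\psi_s\|_r^{2\sigma+1}$. So $\mathcal I(\varrho)\leq1$ implies, almost surely,
\begin{align}\label{eq:Ak}
\Big(\mu\int_{I_k}\|G_s\|_{r'}^P\,ds\Big)^{1/P}\leq A_k\coloneqq M^{2\sigma+1}(1+k)^{-\nu}.
\end{align}

For $s\in I_k$ let $\zeta^k_s\coloneqq\phi_s-S(s,t_k)\phi_{t_k}$. This process belongs to $L^p(\Omega,C(I_k,H^1))$. By \eqref{eq:mild} with $s_0=t_k$, it satisfies $\zeta^k=h^k+\Gamma(\zeta^k)$, where
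\begin{align*}
h^k_s\coloneqq i\int_{t_k}^se^{-\mu(s-u)/2}U(s-u)G_u\,du.
\end{align*}
By \eqref{eq:p} we have $\beta P'<1$ and $P>q'$. Thus \eqref{eq:disp}, \eqref{eq:str}, \eqref{eq:Ak} and H\"older's inequality give, for $t\geq s$,
\begin{align*}
\|U(t-s)h^k_s\|_r&\lesssim\int_{t_k}^s(s-u)^{-\beta}\|G_u\|_{r'}\,du\lesssim\mu^{\beta-1}A_k,\\
\|h^k_s\|_2&\lesssim\|G\|_{L^{q'}(I_k,L^{r'})}\leq\mu^{\beta/2-1}A_k.
\end{align*}
Inequality \eqref{eq:short}, with $\ell=r$ and with $\ell=2$, yields for $s\in I_k$ and $t\geq s$
\begin{align}\label{eq:zeta}
\|U(t-s)\zeta^k_s\|_{p,r}\lesssim\mu^{\beta-1}A_k,\qquad
\|\zeta^k_s\|_{p,2}\lesssim\mu^{\beta/2-1}A_k.
\end{align}

Now let $t\in I_m$. The flow property of $S$ gives the telescopic identity
\begin{align*}
\phi_t-S(t,0)\psi_0=\zeta^m_t+\sum_{k=0}^{m-1}S(t,t_{k+1})\zeta^k_{t_{k+1}}.
\end{align*}
Each $\zeta^k_{t_{k+1}}$ is $\F_{t_{k+1}}$-measurable. By \eqref{eq:linA}, \eqref{eq:zeta} and $\lambda\leq\mu^{1/2}$,
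\begin{align*}
\|S(t,t_{k+1})\zeta^k_{t_{k+1}}\|_{p,r}
&\lesssim\big(\mu^{\beta-1}+\lambda^\beta\mu^{\beta/2-1}\big)A_k\,w(t-t_{k+1})^\gamma\\
&\lesssim\mu^{\beta-1}A_k(1+m-k)^{-\gamma}.
\end{align*}
By \eqref{eq:zeta}, the term $\zeta^m_t$ obeys the last bound with $k=m$. Summing by means of \eqref{eq:conv} and \eqref{eq:nu}, we obtain
\begin{align*}
\|\phi_t-S(t,0)\psi_0\|_{p,r}\lesssim\mu^{\beta-1}M^{2\sigma+1}(1+m)^{-\gamma}.
\end{align*}
The claim follows from \eqref{eq:Lambda}.
\end{proof}

\subsection{Proof of Theorems~\ref{thm:main} and~\ref{thm:decay}}

\begin{proof}
Lemma~\ref{lem:datum} and Proposition~\ref{prop:nonlinear} give
\begin{align*}
\|\phi_t\|_{p,r}\lesssim(1+R)M\mu^{-\kappa'}w(t)^{(1-\theta)\gamma}.
\end{align*}
On $\{\varrho<\infty\}$ we have $\varrho<T^*$ by Proposition~\ref{prop:local}, and hence $\mathcal I(\varrho)=1$. Since $\psi=\phi$ before time $\varrho$, \eqref{eq:p} yields
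\begin{align*}
\PP\{\varrho<\infty\}\leq\E\,\mathcal I(\varrho)
\lesssim(1+R)^p\mu^{-\kappa'p}\int_0^\infty\mu\,w(t)^{\theta\gamma p}\,dt
\lesssim(1+R)^p\mu^{-n}.
\end{align*}
The event $\Omega_0\coloneqq\{\varrho=\infty\}$ is contained in $\{T^*=\infty\}$, so Theorem~\ref{thm:main} follows.

On $\Omega_0$ we have $\psi=\phi$ at all times. The first bound of Lemma~\ref{lem:datum}, Proposition~\ref{prop:nonlinear} and $M\leq\Lambda^\beta$ give
\begin{align*}
\|\phi_t\|_{p,r}\lesssim(1+R)\Lambda^\beta w(t)^\gamma.
\end{align*}
As $p\geq n$, this proves Theorem~\ref{thm:decay}.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:white}}

\begin{proof}
Take $n=2$. If $d=1$, then $\mu=\epsilon^2N$, and $N\geq K\mu^{1-\alpha}$ for large $N$ because $\alpha>0$. If $d=2$ and $\sigma=1$, then $\alpha=1/2$ and the condition reads $\epsilon\leq\epsilon_0\coloneqq1/K$. In both cases Theorem~\ref{thm:main} gives the bound $O(N^{-2})$, and the Borel--Cantelli lemma gives the almost sure statement.

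Finally, $\alpha\beta=(1-\beta)/(2\sigma)\leq1/4$ in both cases, while $\gamma=3d/8$. So the bound in Theorem~\ref{thm:decay} tends to zero for each $t>0$.
\end{proof}

\section{Proof of Proposition~\ref{prop:linear}}\label{sec:proof}

By shifting the filtration and the Brownian motions we may take $s=0$. We may also assume $f\in L^p(\Omega,H^k)$ for every $k$. This is automatic in \eqref{eq:linB}. In \eqref{eq:linA}, convolving $f$ with a smooth approximation of the identity does not increase the right-hand side, and one passes to the limit by \eqref{eq:mass} and Fatou's lemma.

Throughout this section $\phi_t\coloneqq S(t,0)f$.

\subsection{Splitting the solution}
Let $t^-\coloneqq\max\{0,t-1/\mu\}$. We write $\phi_{t^-}$ by means of \eqref{eq:mild} with $s_0=0$, and evolve each term up to time $t$. This gives $\phi_t=\phi^\sharp_t+\phi^\flat_t$, where
\begin{align*}
\phi^\sharp_t\coloneqq e^{-\mu t^-/2}S(t,t^-)U(t^-)f,\qquad
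\phi^\flat_t\coloneqq S(t,t^-)\Gamma_{t^-}(\phi).
\end{align*}
The first term is exponentially small. Indeed, \eqref{eq:shortS} gives
\begin{align}\label{eq:sharp}
\|\phi^\sharp_t\|_{p,\ell}\lesssim e^{-\mu t/2}\|U(t)f\|_{p,\ell},
\end{align}
and \eqref{eq:mass} gives, almost surely,
\begin{align}\label{eq:L2}
\|\phi^\sharp_t\|_2\lesssim e^{-\mu t/2}\|f\|_2,\qquad\|\phi^\flat_t\|_2\leq2\|f\|_2.
\end{align}

To treat the second term, define for $0\leq s\leq t$
\begin{gather*}
\rho^t_s\coloneqq|U(t-s)\phi_s|^2,\qquad v(\eta)\coloneqq(1+|\eta|/\lambda)^{-d},\\
Y(t,s)\coloneqq\|v\,\hat\rho^t_s\|_{p/2,2}.
\end{gather*}
Here $\rho^t_s$ is the density that would be seen at time $t$ if the noise stopped at time $s$, and $Y$ measures it in a rescaled $H^{-d}$ norm. Since $|\hat\rho^t_s|\leq\|f\|_2^2$, the function $Y$ is bounded.

\begin{lemma}\label{lem:flat}
For $4\leq\ell<\infty$,
\begin{align*}
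\|\phi^\flat_t\|_{p,\ell}^2\lesssim\lambda^{2\beta_\ell-d/2}\int_0^t\mu e^{-\mu(t-s)}Y(t,s)\,ds.
\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:shortS} and \eqref{eq:Gamma},
\begin{align*}
\|\phi^\flat_t\|_{p,\ell}^2\lesssim\|U(t-t^-)\Gamma_{t^-}(\phi)\|_{p,\ell}^2
\lesssim\int_0^{t^-}\mu e^{-\mu(t-s)}\|g_{t-s}*\rho^t_s\|_{p/2,\ell/2}\,ds.
\end{align*}
In the integral $N(t-s)\geq1/\lambda$. As $Q$ is a Schwartz function, it follows that $|\hat g_{t-s}|\lesssim v^2$. Define $a\in(2,\infty]$ by $1/a=1/2-2/\ell$. The Hausdorff--Young and H\"older inequalities give
\begin{align*}
\|g_{t-s}*\rho^t_s\|_{\ell/2}\lesssim\|v^2\hat\rho^t_s\|_{(\ell/2)'}\leq\|v\|_a\|v\hat\rho^t_s\|_2.
\end{align*}
It remains to note that $\|v\|_a\lesssim\lambda^{d/a}=\lambda^{2\beta_\ell-d/2}$.
\end{proof}

\subsection{The equation for the density}
Fix $t$ and $\eta$, and write $\tau=t-s$. The process $\Psi_s\coloneqq U(t-s)\phi_s$ satisfies
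\begin{align*}
d\Psi_s=-\frac\mu2\Psi_s\,ds-i\sum_jU(\tau)(e_j\phi_s)\,dB^j_s.
\end{align*}
By \eqref{eq:gal} and the unitarity of $U(\tau)$, for $f_1,f_2\in L^2$,
\begin{align*}
\int e^{-i\eta\cdot x}\,U(\tau)f_1\,\overline{U(\tau)f_2}\,dx
=e^{-i\tau|\eta|^2}\int e^{-i\eta\cdot x}f_1(x)\overline{f_2(x+2\tau\eta)}\,dx.
\end{align*}
We apply It\^o's formula to $\int e^{-i\eta\cdot x}|\Psi_s|^2dx$, using this identity for the martingale and \eqref{eq:spread} for the second order term. The result is
\begin{align}\label{eq:density}
d\hat\rho^t_s(\eta)=-\mu\big(1-Q(2N\tau\eta)\big)\hat\rho^t_s(\eta)\,ds+\sum_jc_j(s,\eta)\,dB^j_s,
\end{align}
where
\begin{align*}
c_j(s,\eta)\coloneqq-ie^{-i\tau|\eta|^2}\int e^{-i\eta\cdot x}\big(e_j(x)-e_j(x+2\tau\eta)\big)\phi_s(x)\overline{\phi_s(x+2\tau\eta)}\,dx.
\end{align*}
For small $\eta$, the drift in \eqref{eq:density} is the eddy diffusion mentioned in the introduction. Its propagator is
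\begin{align*}
D_{u,s}(\eta)\coloneqq\exp\Big(-\mu\int_u^s\big(1-Q(2N(t-u')\eta)\big)\,du'\Big)\leq1.
\end{align*}

\begin{lemma}\label{lem:D}
For $0\leq u\leq s\leq t$ we have $\|vD_{u,s}\|_2^2\lesssim\lambda^dw(s-u)^{3d/2}$.
\end{lemma}

\begin{proof}
Let $\delta\coloneqq s-u$. Since $\|v\|_2^2\lesssim\lambda^d$, we may assume $\mu\delta\geq1$. On the first half of $[u,s]$ we have $t-u'\geq\delta/2$. By \eqref{eq:Q}, there is thus $c>0$ such that
\begin{align*}
D_{u,s}(\eta)^2\leq e^{-c\mu\delta}+e^{-c\mu N^2\delta^3|\eta|^2}.
\end{align*}
Therefore $\|vD_{u,s}\|_2^2\lesssim\lambda^de^{-c\mu\delta}+(\mu N^2\delta^3)^{-d/2}$, and the last term equals $\lambda^d(\mu\delta)^{-3d/2}$.
\end{proof}

\subsection{Controlling the martingale}

\begin{lemma}\label{lem:c}
For all $s\leq t$ and $\eta\in\R^d$, almost surely,
\begin{align}
\sum_j|c_j(s,\eta)|^2&\lesssim\mu N^{-d}\|\phi_s\|_4^4,\label{eq:c1}\\
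\sum_j|c_j(s,\eta)|^2&\lesssim\mu N^{-d}\|\phi^\flat_s\|_4^4+\mu e^{-\mu s}\|f\|_2^4.\label{eq:c2}
\end{align}
\end{lemma}

\begin{proof}
After a change of variables, $c_j$ is a sum of two terms of the form $\int e_jh$. In each of them $h$ is independent of $j$, and equals $\phi_s\overline{\phi_s(\cdot+y)}$ times a function of modulus one, with $y=\pm2\tau\eta$. Since $\|h\|_2\leq\|\phi_s\|_4^2$, the second inequality in \eqref{eq:cov} gives \eqref{eq:c1}.

For \eqref{eq:c2}, write
\begin{align*}
\phi_s\overline{\phi_s(\cdot+y)}=\phi^\flat_s\overline{\phi^\flat_s(\cdot+y)}
+\Big(\phi^\sharp_s\overline{\phi_s(\cdot+y)}+\phi^\flat_s\overline{\phi^\sharp_s(\cdot+y)}\Big).
\end{align*}
The first term is treated as before. By \eqref{eq:L2}, the bracket has $L^1$ norm $\lesssim e^{-\mu s/2}\|f\|_2^2$, and we apply to it the first inequality in \eqref{eq:cov}.
\end{proof}

The mild form of \eqref{eq:density}, multiplied by $v$, is the following identity in $L^2(d\eta)$:
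\begin{align*}
v\hat\rho^t_s=vD_{0,s}\hat\rho^t_0+\sum_j\int_0^svD_{u,s}\,c_j(u,\cdot)\,dB^j_u.
\end{align*}
Suppose that $Z$ is a continuous function with $\|\sum_j|c_j(u,\eta)|^2\|_{L^{p/4}(\Omega)}\lesssim Z(u)$ for all $u\leq t$ and all $\eta$. We use \eqref{eq:bdg} with exponents $p/2$ and $2$, then Minkowski's inequality and Lemma~\ref{lem:D}. This gives
\begin{align}\label{eq:Y}
Y(t,s)^2\lesssim\|vD_{0,s}\hat\rho^t_0\|_{p/2,2}^2+\lambda^d\int_0^sw(s-u)^{3d/2}Z(u)\,du.
\end{align}
The kernel is integrable in every dimension, because $3d/2>1$.

\subsection{Proof of Proposition~\ref{prop:linear}}

\begin{proof}
Note that $\lambda/N=\mu/N^2\leq c_0$. Fix $T<\infty$ and set
\begin{align*}
\mathcal Y\coloneqq\sup_{0\leq s\leq t\leq T}w(s)^{-3d/4}Y(t,s)<\infty.
\end{align*}
Lemma~\ref{lem:flat} and \eqref{eq:conv} give, for $u\leq T$ and $\ell\geq4$,
\begin{align}\label{eq:flatY}
\|\phi^\flat_u\|_{p,\ell}^2\lesssim\lambda^{2\beta_\ell-d/2}\,\mathcal Y\,w(u)^{3d/4}.
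\end{align}
For $\ell=4$ the power of $\lambda$ disappears. By \eqref{eq:c2} we may therefore take in \eqref{eq:Y}
\begin{align*}
Z(u)=\mu\big(N^{-d}\mathcal Y^2+\|f\|_{p,2}^4\big)w(u)^{3d/2}.
\end{align*}
The first term on the right of \eqref{eq:Y} is $\lesssim\lambda^dw(s)^{3d/2}\|f\|_{p,2}^4$, by Lemma~\ref{lem:D} and $|\hat\rho^t_0|\leq\|f\|_2^2$. Using \eqref{eq:conv} once more, we find
\begin{align*}
\mathcal Y^2\lesssim\lambda^d\|f\|_{p,2}^4+c_0^d\,\mathcal Y^2.
\end{align*}
The implicit constant depends only on $d,\vartheta,p$. For $c_0$ small we conclude that $\mathcal Y\lesssim\lambda^{d/2}\|f\|_{p,2}^2$, uniformly in $T$. Then \eqref{eq:flatY} gives, for $\ell\geq4$,
\begin{align*}
\|\phi^\flat_t\|_{p,\ell}\lesssim\lambda^{\beta_\ell}w(t)^{3\beta^*_\ell/2}\|f\|_{p,2}.
\end{align*}
The same bound holds for $2\leq\ell<4$, by H\"older's inequality between the case $\ell=4$ and \eqref{eq:L2}. Together with \eqref{eq:sharp}, this proves \eqref{eq:linA}.

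Suppose now that $\hat f$ is supported in $\{|\eta|\leq L\}$. Bernstein's inequality gives
\begin{align}\label{eq:bern}
\|U(t)f\|_{p,\ell}\lesssim L^{\beta_\ell}\|f\|_{p,2}.
\end{align}
Let $A\coloneqq L^{d/4}\|f\|_{p,2}$ and $\mathcal Y_0\coloneqq\sup_{s\leq t}Y(t,s)<\infty$. By Plancherel's theorem and \eqref{eq:bern}, the first term on the right of \eqref{eq:Y} is $\lesssim A^4$. By \eqref{eq:sharp} and Lemma~\ref{lem:flat}, $\|\phi_u\|_{p,4}^2\lesssim A^2+\mathcal Y_0$. So \eqref{eq:c1} allows the choice $Z=\mu N^{-d}(A^4+\mathcal Y_0^2)$, and \eqref{eq:Y} becomes
\begin{align*}
\mathcal Y_0^2\lesssim A^4+c_0^d\,(A^4+\mathcal Y_0^2).
\end{align*}
After decreasing $c_0$ we obtain $\mathcal Y_0\lesssim A^2$. Lemma~\ref{lem:flat} now gives, for $\ell\geq4$,
\begin{align*}
\|\phi^\flat_t\|_{p,\ell}\lesssim\lambda^{\beta_\ell-\beta^*_\ell}L^{\beta^*_\ell}\|f\|_{p,2}.
\end{align*}
This extends to $2\leq\ell<4$ by interpolation with \eqref{eq:L2}, as before. Adding \eqref{eq:sharp} and using \eqref{eq:bern}, we arrive at \eqref{eq:linB}.
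\end{proof}

\end{document}
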